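\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{mathptmx}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{dfn}[lem]{Definition}

\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\id}{id}
\newcommand{\cc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\wt}{\widetilde}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\pt}{\mathsf{pt}}
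\newcommand{\Lm}{L_{\mathrm{mot}}}
\newcommand{\Ln}{L_{\mathrm{nis}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sk}{\mathsf S_k}

\begin{document}

\title{Framed motives and stable homotopy theory at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that $p$ acts invertibly on the sections of any $n$-effective motivic spectrum over a noetherian
$\bb F_p$-scheme, provided $n$ exceeds the $p$-ranks of the residue fields. As an application, Garkusha's
reconstruction of stable homotopy theory from framed correspondences is made integral, and the $p$-primary part
of the framed motive of every smooth variety, evaluated at a perfect base field, is identified with motivic homology.
A second application removes the inversion of $p$ from Levine's convergence theorem for the slice tower.
\end{abstract}

\maketitle
\thispagestyle{empty}
\pagestyle{plain}

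\tableofcontents

\section{Introduction}

Away from the characteristic, classical stable homotopy theory is encoded in framed correspondences.
Garkusha~\cite{Gar} assembles the framed correspondences of a field $k$ into a commutative symmetric ring spectrum
$\Sk$ and writes $SH_k$ for the homotopy category of its modules. If $k$ is algebraically closed of exponential
characteristic $e$, he proves that extension of scalars is an equivalence
$SH[1/e]\simeq SH_k[1/e]$~\cite[Theorem~4.15]{Gar}. The spectrum underlying $\Sk$ is the case $Y=\pt$ of the framed motive
$M_{fr}(Y)(\pt)$ of Garkusha and Panin~\cite{GP}, and the proof rests on the comparison theorems of
Levine~\cite{Lev14} and Wilson--{\O}stv{\ae}r~\cite{WO}. In characteristic $p>0$ it says nothing about the prime $p$.

The following is known at that prime. Bachmann~\cite{Bac} showed that $p$-local motivic mapping spectra over
$\bb F_p$-schemes are $H\bb Z_{(p)}$-modules, so $SH_k$ cannot be $SH$. Recently Bachmann and Hopkins~\cite{BH}
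determined the motivic Steenrod algebra at the characteristic, and with it the $p$-completed homotopy groups of
the motivic sphere and of $MGL$ over fields. These two spectra are cellular. The suspension spectrum of a general smooth variety is not,
and the usual methods for treating it need either resolution of singularities or the inversion of $p$.

In this paper we prove a vanishing theorem which applies to all effective spectra.
Let $S$ be a noetherian separated $\bb F_p$-scheme of finite dimension whose residue fields $K$ satisfy $[K:K^p]\leq p^d$. Theorem~\ref{main} says that
\begin{equation}\label{slogan}
\text{\it $p$ acts invertibly on $E(S)$ for every $(d+1)$-effective motivic spectrum $E$ over $S$.}
\end{equation}
The scheme may be singular, $E$ may be a $T$-spectrum or only an $S^1$-spectrum, and no cellularity, dualizability or
connectivity is assumed. The bound is sharp for every field (Remark~\ref{sharp}).

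The first application is an integral reconstruction theorem. For a perfect field $k$ and any effective $E\in SH(k)$,
Theorem~\ref{glue} shows that $E(\pt)$ is glued from $E(\pt)[1/p]$ and the motivic homology of $E$. This covers $M_{fr}(Y)(\pt)$ for every smooth $Y$.
For $Y=\pt$ and $k$ algebraically closed one gets (Theorem~\ref{recover})
   $$\Sk\simeq\cc S[1/p]\times_{H\bb Z[1/p]}H\bb Z,\qquad \Mod\Sk\simeq Sp[1/p]\times_{D(\bb Z[1/p])}D(\bb Z),$$
and inverting $p$ gives back Garkusha's equivalence. The $p$-adic homotopy groups needed for the case $Y=\pt$ are also
contained in~\cite[\S1.2]{BH}, and we claim no priority for them. What we add is the statement for
arbitrary $E$ and, in~\eqref{slogan}, for arbitrary $S$. We also prove that framed motives at $\pt$ and Suslin homology with
$\bb Z/p^\nu$-coefficients are birational invariants of smooth varieties (Theorem~\ref{bir}). For Suslin homology
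this was shown by Geisser~\cite[Section~3]{Gei} assuming resolution of singularities.

The second application concerns the slice tower. Levine~\cite{Lev13} proved Voevodsky's convergence
conjecture~\cite[Conjecture~13]{Voe02} over perfect fields of finite cohomological dimension after inverting $p$, and
asked about the $p$-torsion. We show that modulo $p$ the slice tower of every motivic spectrum is finite on each smooth scheme and
in each weight (Theorem~\ref{finite}), and that Levine's theorem holds integrally (Theorem~\ref{converge}).

For motivic cohomology of fields, \eqref{slogan} follows from the theorem of Geisser and Levine~\cite{GL}. The idea of
exhibiting a Frobenius operator which is both invertible and divisible by $p$ goes back to the work of
Hiller~\cite{Hil} and Kratzer~\cite{Kra} on the $K$-theory of perfect rings. In motivic homotopy theory, Frobenius and perfection have been studied
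in~\cite{EK,RS,DHW,Gar2}. In particular, \cite{DHW} shows that $p$ is invertible in the perfect motivic homotopy category,
and~\cite{Gar2} extends the module-theoretic results of~\cite{Gar} to imperfect fields with $p$ inverted.
Our base is not perfect, so its Frobenius is not invertible. We use the Frobenius of the algebraic simplices
over $S$ instead. It is invertible by homotopy invariance, and we show that it is locally nilpotent modulo $p$ on classes
with supports of large codimension. To provide classes with such supports we use the quasi-finite supports of Friedlander and
Suslin~\cite{FS}. The proof of~\eqref{slogan} uses neither~\cite{GL} nor~\cite{BH}. The only statement of the paper that
depends on the preprint~\cite{BH} is Corollary~\ref{range}.

\subsubsection*{Notation.}
We work with stable $\infty$-categories, so limits and colimits are homotopy limits and colimits.
\vspace{0.08in}

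\begin{tabular}{l|l}
$S$ & a noetherian separated $\bb F_p$-scheme of finite Krull dimension\\
$k$ and $\pt$ & a perfect field of characteristic $p>0$ and $\spec k$\\
$\Sm/S$ & smooth separated $S$-schemes of finite type\\
$V^{(p)}$ & the base change of $V\in\Sm/S$ along the Frobenius of $S$\\
$F_{V/S}$ & the relative Frobenius $V\to V^{(p)}$\\
$Sp$, $\cc S$, $H\bb Z$ & ordinary spectra, the sphere, the Eilenberg--Mac Lane spectrum\\
$\one$, $M\bb Z$ & the motivic sphere and the motivic cohomology spectrum\\
$T$, $\bb G$ & $\bb A^1/(\bb A^1-0)$ and the pointed scheme $(\bb G_m,1)$
\end{tabular}

\section{Frobenius and supports}\label{frob}

A presheaf of spectra on $\Sm/S$ is a Nisnevich sheaf if and only if it vanishes on $\emptyset$ and takes elementary
distinguished squares to cartesian squares~\cite{MV}. Let $SH_{S^1}(S)$ be the category of $\bb A^1$-invariant Nisnevich sheaves of spectra.
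Since spectra form a stable category, both conditions are preserved by sectionwise colimits. We write $X_+$ for the object of $SH_{S^1}(S)$
corepresenting evaluation at $X\in\Sm/S$, and $X/U$ for the cofibre of $U_+\to X_+$. For a presheaf $G$ and a closed subset $W\subset X$ put
   $$G_W(X):=\fib(G(X)\to G(X-W)).$$
If $G\in SH_{S^1}(S)$, this is the mapping spectrum $\map(X/(X-W),G)$.

We use the following standard consequences of Nisnevich descent. The object $X/(X-W)$ does not change if $X$ is replaced by an \'etale
neighbourhood of $W$ (excision), and it takes disjoint unions of supports to direct sums. There are natural equivalences
   $$X/(X-W)\wedge X'/(X'-W')\simeq(X\times X')/(X\times X'-W\times W').$$
For $V\subset X$ open and $G\in SH_{S^1}(S)$ there is a fibre sequence
\begin{equation}\label{loc}
G_{W-V}(X)\to G_W(X)\to G_{W\cap V}(V).
\end{equation}
Let $c:\bb P^1_+\to\bb P^1/(\bb P^1-0)\simeq T$ be the quotient map. It is a split epimorphism, because the composite
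$(\bb P^1-0)_+\to\bb P^1_+\to S_+$ is an equivalence.

\begin{dfn}
(1) A spectrum $A$ is {\it $p$-invertible\/} if $p:A\to A$ is an equivalence, that is, if $A/p=0$.

(2) The {\it $p$-rank\/} of a field $K\supset\bb F_p$ is $r_p(K):=\dim_K\Omega_{K/\bb F_p}$. When it is finite, $[K:K^p]=p^{r_p(K)}$.
The {\it $p$-rank\/} $r_p(S)$ of a scheme is the supremum of the $p$-ranks of its residue fields.
\end{dfn}

The homotopy groups of $A/p$ are always killed by $p^2$, so they vanish as soon as they are $p$-divisible. A finite $p$-rank is unchanged by a finite
field extension and grows by one on adjoining a variable. Hence
\begin{equation}\label{rank}
r_p(X)\leq r_p(S)+m
\end{equation}
whenever $X\to S$ is of finite type with fibres of dimension at most $m$. A variety of dimension $d$ over a perfect field has $p$-rank $d$.

The next lemma is known. The Artin--Schreier homotopy in its proof appears, for framed correspondences, in~\cite[Lemma~1.2]{Gar2}.

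\begin{lem}\label{AS}
The endomorphism $F_T$ of $T$ induced by $t\mapsto t^p$ is divisible by $p$ in $SH_{S^1}(S)$.
\end{lem}

\begin{proof}
The formula $h_\lambda[t:u]=[t^p-\lambda tu^{p-1}:u^p]$ defines a morphism $\bb P^1\times\bb A^1\to\bb P^1$. Therefore $F_Tc=ch_0=ch_1$.
The preimage of $0$ under $h_1(t)=t^p-t$ is the disjoint union of the sections $i\in\bb F_p$. Let $O_i\subset\bb P^1$ be the complement of the sections
$j\in\bb F_p$, $j\ne i$. Then $ch_1=\sum_iu_i$, where $u_i$ is the composite
   $$\bb P^1_+\to\bb P^1/(\bb P^1-i)\simeq O_i/(O_i-i)\xrightarrow{h_1}\bb P^1/(\bb P^1-0).$$
The translation $\tau_i(t)=t+i$ maps $(O_0,0)$ isomorphically to $(O_i,i)$ and satisfies $h_1\tau_i=h_1$. Thus $u_i\tau_i=u_0$.
As $\tau_i$ is $\bb A^1$-homotopic to the identity of $\bb P^1$, we get $u_i=u_0$. By construction $u_0=gc$ for an endomorphism $g$ of $T$.
So $F_Tc=p\,gc$, and $F_T=pg$ because $c$ is a split epimorphism.
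\end{proof}

\begin{lem}\label{local}
Let $V\in\Sm/S$, let $(x,y):V\to\bb A^1_S\times_S\bb A^{r-1}_S$ be \'etale, and let $W$ be a closed subset of $H:=\{x=0\}$.
For any $G\in SH_{S^1}(S)$ the image of
   $$F_{V/S}^*:\pi_*G_{W^{(p)}}(V^{(p)})\to\pi_*G_W(V)$$
lies in $p\cdot\pi_*G_W(V)$.
\end{lem}

\begin{proof}
The map $y:H\to\bb A^{r-1}_S$ is \'etale. In the fibre product $V\times_{\bb A^r_S}(\bb A^1\times H)$ the locus $x=0$ is $H\times_{\bb A^{r-1}_S}H$,
and the diagonal is open and closed in this locus. Remove the rest of the locus from the fibre product and call the result $V'$. The two
projections make $V'$ an \'etale neighbourhood of $H$ in $V$ and of $0\times H$ in $\bb A^1\times H$. Excision gives equivalences
   $$V/(V-W)\xleftarrow{\sim}V'/(V'-W)\xrightarrow{\sim}(\bb A^1\times H)/(\bb A^1\times H-0\times W)\simeq T\wedge H/(H-W).$$
The same is true after base change along the Frobenius of $S$. The relative Frobenius is natural for $S$-morphisms and compatible with products.
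Hence these equivalences identify $F_{V/S}:V/(V-W)\to V^{(p)}/(V^{(p)}-W^{(p)})$ with $F_T\wedge F_{H/S}$. This map is divisible by $p$ by Lemma~\ref{AS}.
\end{proof}

\begin{dfn}
Let $\phi$ be the $S$-endomorphism of $\bb A^r_S$ which raises each coordinate to the $p$th power. For $X\in\Sm/S$ equipped with an \'etale map to $\bb A^r_S$,
let $X_N\to\bb A^r_S$ be the base change of that map along $\phi^N$. The {\it Frobenius tower\/} of $X$ is
   $$X=X_0\leftarrow X_1\leftarrow X_2\leftarrow\cdots.$$
Its maps are finite universal homeomorphisms. The preimage in $X_N$ of a subset $W\subset X$ is denoted by $W_N$.
\end{dfn}

\begin{lem}\label{tower}
The functors $X\mapsto X_1$ and $X\mapsto X^{(p)}$ are mutually inverse autoequivalences of the small Nisnevich site of $\bb A^r_S$.
There are isomorphisms $(X_{N+1})^{(p)}\cong X_N$ under which the projection $X_{N+1}\to X_N$ becomes $F_{X_{N+1}/S}$.
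\end{lem}

\begin{proof}
Since $\phi$ is a universal homeomorphism, the base change functor $\phi^*$ is an equivalence on \'etale $\bb A^r_S$-schemes~\cite[Tag~04DZ]{Stacks}.
Since $\phi$ is the relative Frobenius of $\bb A^r_S$, for $V$ \'etale over $\bb A^r_S$ the map $F_{V/S}$ induces an isomorphism
$V\cong\phi^*(V^{(p)})$~\cite[Tag~0EBS]{Stacks}. So the two functors are inverse to each other. Both are base changes, and so they preserve Nisnevich coverings.
Taking $V=X_{N+1}$ gives $\phi^*X_N\cong\phi^*((X_{N+1})^{(p)})$. This isomorphism is the base change of a unique isomorphism
$X_N\cong(X_{N+1})^{(p)}$, which has the stated property.
\end{proof}

The main result of the section says that classes with small supports die modulo $p$ in the Frobenius tower.

\begin{prop}\label{nil}
Let $X\in\Sm/S$ be \'etale over $\bb A^r_S$, and let $W\subset X$ be a closed subset with $r_p(k(w))<r$ for all $w\in W$. Then
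$\colim_NG_{W_N}(X_N)$ is $p$-invertible for every $G\in SH_{S^1}(S)$.
\end{prop}

\begin{proof}
For $V$ open in $X$ and $Z$ closed in $V$ put $A_Z(V):=\colim_N(G/p)_{Z_N}(V_N)$. We must show that $A_W(X)=0$, and it is enough to show that its
homotopy groups are $p$-divisible. By noetherian induction we may assume that $W\neq\emptyset$ and $A_Z(X)=0$ for all closed $Z\subsetneq W$.
By~\eqref{loc} the restriction
\begin{equation}\label{res}
A_W(X)\to A_{W\cap V}(V)
\end{equation}
is then an equivalence for every open $V\subset X$ meeting $W$.

Take $\alpha\in\pi_iA_W(X)$ and represent it on some $X_N$. Let $w$ be the generic point of an irreducible component of $W_{N+1}$. Its residue field
is finite over a residue field of $W$, so $r_p(k(w))<r$. In the exact sequence
   $$\mathfrak m_w/\mathfrak m_w^2\xrightarrow{d}\Omega_{X_{N+1}/S}\otimes k(w)\to\Omega_{k(w)/S}\to0$$
the middle term has dimension $r$. The right term is a quotient of $\Omega_{k(w)/\bb F_p}$ and has dimension less than $r$. Hence there is
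$x\in\mathfrak m_w$ whose differential is non-zero in the middle term. Choose germs $y_1,\ldots,y_{r-1}$ at $w$ such that $dx,dy_1,\ldots,dy_{r-1}$ is a basis of it.

The map $(x,y)$ to $\bb A^r_S$ is defined and \'etale on an open neighbourhood of $w$. Shrink the neighbourhood so that it meets no other component of $W_{N+1}$.
It has the form $V_{N+1}$ with $V\subset X$ open, as $X_{N+1}\to X$ is a homeomorphism. Since $x$ vanishes at $w$, it vanishes on $(W\cap V)_{N+1}$.
By Lemmas~\ref{tower} and~\ref{local}, the image of
   $$\pi_i(G/p)_{(W\cap V)_N}(V_N)\to\pi_i(G/p)_{(W\cap V)_{N+1}}(V_{N+1})$$
consists of multiples of $p$. So the image of $\alpha$ under the equivalence~\eqref{res} is divisible by $p$, and therefore so is $\alpha$.
\end{proof}

\section{Sections of effective spectra}\label{effective}

Let $\Delta^\bullet_S$ be the standard cosimplicial scheme. For a presheaf of spectra $P$ on $\Sm/S$, the Suslin complex $C_*P(U):=|P(U\times_S\Delta^\bullet_S)|$
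is the $\bb A^1$-localization of $P$. If $P$ is a Nisnevich sheaf then so is $C_*P$, being a colimit of sheaves. The localization functor onto $SH_{S^1}(S)$
is therefore
   $$\Lm=C_*\Ln,$$
where $\Ln$ is Nisnevich sheafification. Its global sections can be controlled by Frobenius towers.

\begin{lem}\label{criterion}
Let $P$ be a presheaf of spectra on $\Sm/S$. Suppose $\colim_NP(U_N)$ is $p$-invertible for every $m\geq0$ and every $U\in\Sm/S$ \'etale over $\bb A^m_S$.
Then $(\Lm P)(S)$ is $p$-invertible.
\end{lem}

\begin{proof}
Replacing $P$ by $P/p$, we may assume that these colimits vanish, and we must show that $(\Lm P)(S)=0$. Put $P':=\Ln P$, so that $(\Lm P)(S)=|P'(\Delta^\bullet_S)|$.

Raising barycentric coordinates to the $p$th power is an endomorphism of the cosimplicial scheme $\Delta^\bullet_S$. On $\Delta^m_S\cong\bb A^m_S$ it is $\phi$.
The canonical map
   $$|P'(\Delta^\bullet_S)|\to|(C_*P')(\Delta^\bullet_S)|$$
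commutes with $\phi^*$, and it is an equivalence because $C_*$ is a localization functor. On its target $\phi^*$ is an equivalence in each simplicial degree, since $C_*P'$ is $\bb A^1$-invariant.
So $\phi^*$ is an equivalence on the source too, and
   $$(\Lm P)(S)\simeq\bigl|m\mapsto\colim(P'(\bb A^m_S)\xrightarrow{\phi^*}P'(\bb A^m_S)\xrightarrow{\phi^*}\cdots)\bigr|.$$

Fix $m$ and restrict to the small Nisnevich site of $\bb A^m_S$. Restriction commutes with sheafification, and so does the autoequivalence of Lemma~\ref{tower}.
Thus $U\mapsto P'(U_N)$ is the sheafification of $U\mapsto P(U_N)$. As sheaves are closed under colimits, $U\mapsto\colim_NP'(U_N)$ is the sheafification of the zero
presheaf $U\mapsto\colim_NP(U_N)$. Taking $U=\bb A^m_S$ shows that the simplicial spectrum above is zero in every degree.
\end{proof}

The first construction in the next definition is due to Friedlander and Suslin~\cite{FS}; see~\cite[Section~10]{Lev10} for general presheaves.

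\begin{dfn}
Fix $n\geq1$. For $U\in\Sm/S$ let $\cc Q(U)$ be the directed set of closed subsets of $U\times\bb A^n$ that are quasi-finite over $U$. For a presheaf of spectra $G$ put
   $$Q^nG(U):=\colim_{W\in\cc Q(U)}G_W(U\times\bb A^n).$$
Quasi-finiteness is stable under any base change $U'\to U$. Hence the complements $U\times\bb A^n-W$ form a pro-object of $\Sm/S$ which is functorial in $U$, and $Q^nG$ is a presheaf.
The map $\id_U\times\phi$ is a natural endomorphism of this pro-object. We set
   $$\wt Q^nG:=\colim(Q^nG\xrightarrow{(\id\times\phi)^*}Q^nG\xrightarrow{(\id\times\phi)^*}\cdots).$$
Since $\phi(0)=0$, forgetting supports and restricting to $U\times0$ defines a map of presheaves $\epsilon:\wt Q^nG\to G$.
\end{dfn}

\begin{prop}\label{Qvanish}
If $G\in SH_{S^1}(S)$ and $n>r_p(S)$, then $(\Lm\wt Q^nG)(S)$ is $p$-invertible.
\end{prop}

\begin{proof}
We check the hypothesis of Lemma~\ref{criterion}. Let $U$ be \'etale over $\bb A^m_S$. Then $X:=U\times\bb A^n$ is \'etale over $\bb A^{m+n}_S$, and its Frobenius tower is
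$X_N=U_N\times\bb A^n$, with $\phi$ acting on the second factor. Since the diagonal is cofinal in $\bb N\times\bb N$,
   $$\colim_N\wt Q^nG(U_N)/p\simeq\colim_N\colim_{W\in\cc Q(U_N)}(G/p)_W(X_N).$$
A homotopy class of the right hand side is represented in $(G/p)_W(X_N)$ for some $N$ and $W$. The fibres of $W\to S$ have dimension at most $m$. By~\eqref{rank},
   $$r_p(k(w))\leq r_p(S)+m<m+n\quad\textrm{for all }w\in W.$$
Proposition~\ref{nil}, applied to $W\subset X_N$ with $r=m+n$, shows that the class vanishes further up the tower.
\end{proof}

For $Y\in\Sm/S$ put $Z:=Y\times(\bb P^1)^n$ and $Z^\circ:=Z-Y\times0$. Then $Z/Z^\circ\simeq Y_+\wedge T^n$, and the quotient map
   $$q=\id\wedge c^{\wedge n}:Z_+\to Y_+\wedge T^n$$
is a split epimorphism. The action of $\bb A^n$ on $(\bb P^1)^n$ by translations gives a morphism
   $$\mu:Z\times\bb A^n\to Z,\qquad(y,x,a)\mapsto(y,x-a).$$

\begin{prop}\label{split}
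If $G=Y_+\wedge T^n$, then $\Lm(\epsilon):\Lm\wt Q^nG\to G$ is a split epimorphism.
\end{prop}

\begin{proof}
View $q$ as an element of $\pi_0G(Z)$. It vanishes on $Z^\circ$, so $\mu^*q\in\pi_0G(Z\times\bb A^n)$ vanishes outside the closed subset
$W:=\mu^{-1}(Y\times0)=\{x=a\}$. Hence $\mu^*q$ lifts to $\pi_0G_W(Z\times\bb A^n)$. The projection $W\to Z$ is an open immersion, so $W\in\cc Q(Z)$, and
the lift defines an element $\wt q\in\pi_0\wt Q^nG(Z)$. As $\mu$ is the identity on $Z\times0$, we have $\epsilon(\wt q)=q$. By the Yoneda lemma, the split epimorphism $q$ factors as
$Z_+\to\Lm\wt Q^nG\to G$.
\end{proof}

Let $SH(S)$ be the category of motivic $T$-spectra, and put $E(X):=\map(\Sigma^\infty_TX_+,E)$ for $E\in SH(S)$. An object of $SH_{S^1}(S)$ or $SH(S)$ is {\it $n$-effective\/} if it
belongs to the localizing subcategory generated by the objects $Y_+\wedge T^n$, $Y\in\Sm/S$, or by their $T$-suspension spectra~\cite{Voe02}. In $SH(S)$ any $n\in\bb Z$ is allowed, and
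{\it effective\/} means $0$-effective. We can now prove the vanishing theorem.

\begin{thm}\label{main}
Let $E$ be an $n$-effective object of $SH_{S^1}(S)$ or of $SH(S)$, and let $X\in\Sm/S$. If $n>r_p(X)$, then $E(X)$ is $p$-invertible.
\end{thm}

\begin{proof}
Restriction to $\Sm/X$ preserves colimits and takes $Y_+\wedge T^n$ to $(X\times_SY)_+\wedge T^n$. So it is enough to treat the case $X=S$ for all base schemes $S$.
Evaluation at $S$ is exact and preserves colimits, and $p$-invertible spectra form a localizing subcategory. So it is enough to treat generators.

For $G=Y_+\wedge T^n\in SH_{S^1}(S)$, the spectrum $G(S)$ is a retract of $(\Lm\wt Q^nG)(S)$ by Proposition~\ref{split}. It is $p$-invertible by
Proposition~\ref{Qvanish}. This proves the theorem for $S^1$-spectra.

For $E=\Sigma^\infty_T(Y_+\wedge T^n)$, the usual formula for stable maps out of a compact object (cf.~\cite[Theorem~5.2]{Voe98}) gives
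   $$E(S)\simeq\colim_j\map_{SH_{S^1}(S)}(T^j,Y_+\wedge T^{n+j}).$$
Since $T^j$ is a retract of $(\bb P^1_S)^j_+$, the $j$th term is a retract of the sections of $Y_+\wedge T^{n+j}$ over $(\bb P^1_S)^j$. By~\eqref{rank} this scheme has $p$-rank
at most $r_p(S)+j<n+j$. So each term is $p$-invertible by the case of $S^1$-spectra, and hence so is the colimit.
\end{proof}

\begin{rem}\label{sharp}
The bound cannot be improved for any field $K$. If $0\leq n\leq r_p(K)$, then $E=\Sigma^\infty_T\bb G^{\wedge n}$ is $n$-effective and
$\pi_0E(\spec K)=K^{MW}_n(K)$ by Morel's theorem~\cite{Mor}. The homomorphism $K^{MW}_n(K)\to K^M_n(K)\xrightarrow{d\log}\Omega^n_{K/\bb F_p}$ is non-zero on the
symbol of $n$ elements of a $p$-basis. So $\pi_0E(\spec K)$ is not $p$-divisible.
\end{rem}

\section{Integral reconstruction}\label{reconstruct}

In this section $k$ is a perfect field of characteristic $p$, so that $r_p(X)=\dim X$ for $X\in\Sm/k$. Recall from~\cite[Section~4]{Gar} the commutative symmetric ring spectrum
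   $$\Sk=(\mathrm{Fr}_0(\Delta^\bullet_k,\pt),\mathrm{Fr}_1(\Delta^\bullet_k,S^1),\mathrm{Fr}_2(\Delta^\bullet_k,S^2),\ldots).$$
We regard it as an $E_\infty$-ring. The category $SH_k$ is the homotopy category of $\Mod\Sk$. We need two known results.

\begin{thm}[Garkusha--Panin, Garkusha]\label{known}
Suppose $k$ is infinite.
\begin{enumerate}
\item There is an equivalence $M_{fr}(Y)(\pt)\simeq(\Sigma^\infty_TY_+)(\pt)$, natural in $Y\in\Sm/k$ \textup{(\cite[Theorem~11.1]{GP}, with~\cite{DP} if $p=2$)}.
\item The underlying spectrum of $\Sk$ is $M_{fr}(\pt)(\pt)$, and $\pi_0\Sk\cong K_0^{MW}(k)$ \textup{\cite[4.11--4.13]{Gar}}.
\item If $k$ is algebraically closed, the unit $\cc S[1/p]\to\Sk[1/p]$ is an equivalence \textup{\cite[Theorem~4.15]{Gar}}.
\end{enumerate}
\end{thm}

\begin{thm}[{Levine~\cite[Theorem~10.5.1]{Lev08}}]\label{zeroslice}
The unit $\one\to M\bb Z$ identifies $M\bb Z$ with the zero slice of $\one\in SH(k)$. In particular, $I:=\fib(\one\to M\bb Z)$ is $1$-effective.
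\end{thm}

The next theorem describes what is lost when $p$ is inverted in the sections of an effective spectrum.

\begin{thm}\label{glue}
For every effective $E\in SH(k)$ the square
   $$\xymatrix{E(\pt)\ar[r]\ar[d]&(M\bb Z\wedge E)(\pt)\ar[d]\\
               E(\pt)[1/p]\ar[r]&(M\bb Z\wedge E)(\pt)[1/p]}$$
is cartesian. In particular, if $k$ is infinite then for every $Y\in\Sm/k$ and $\nu\geq1$ there is a natural equivalence
   $$M_{fr}(Y)(\pt)/p^\nu\simeq(M\bb Z/p^\nu\wedge Y_+)(\pt).$$
\end{thm}

\begin{proof}
The fibre of the top map is $(I\wedge E)(\pt)$, and the fibre of the bottom map is obtained from it by inverting $p$. The spectrum $I\wedge E$ is $1$-effective by
Theorem~\ref{zeroslice}, and $r_p(\pt)=0$. By Theorem~\ref{main} the first fibre is already $p$-invertible. So the square is cartesian and its top map is an equivalence modulo $p^\nu$.
For the last claim take $E=\Sigma^\infty_TY_+$ and use Theorem~\ref{known}(1).
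\end{proof}

\begin{cor}
If $k$ is infinite and $Y$ is smooth projective of pure dimension $r$, then
   $$\pi_i(M_{fr}(Y)(\pt)/p^\nu)\cong H^{r-i}_{\mathrm{Zar}}(Y,W_\nu\Omega^r_{Y,\log}).$$
In particular, these groups vanish unless $0\leq i\leq r$.
\end{cor}

\begin{proof}
By duality for smooth projective varieties~\cite{Riou} and the Thom isomorphism, the group $\pi_i(M\bb Z/p^\nu\wedge Y_+)(\pt)$ is $H^{2r-i}(Y,\bb Z/p^\nu(r))$. It remains to use Theorem~\ref{glue} and the
quasi-isomorphism $\bb Z/p^\nu(r)\simeq W_\nu\Omega^r_{\log}[-r]$ of Geisser and Levine~\cite[Section~8]{GL}.
\end{proof}

The case $E=\one$ of Theorem~\ref{glue} gives the integral form of~\cite[Theorem~4.15]{Gar}.

\begin{thm}\label{recover}
Let $k$ be algebraically closed of characteristic $p$.
\begin{enumerate}
\item $\pi_0\Sk=\bb Z$, and the unit induces isomorphisms $\pi_i(\cc S)[1/p]\cong\pi_i\Sk$ for all $i\ne0$.
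\item There is an equivalence of $E_\infty$-rings $\Sk\simeq\cc S[1/p]\times_{H\bb Z[1/p]}H\bb Z$.
\item Extension of scalars is a symmetric monoidal equivalence
   $$\Mod\Sk\xrightarrow{\sim}Sp[1/p]\times_{D(\bb Z[1/p])}D(\bb Z).$$
Under it the functor $SH\to SH_k$ takes a spectrum $N$ to the pair $(N[1/p],H\bb Z\wedge N)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1). By Theorem~\ref{known}, $\Sk\simeq\one(\pt)$ as spectra and $\pi_0\Sk\cong K_0^{MW}(k)=\bb Z$. In the fibre sequence
   $$I(\pt)\to\one(\pt)\to M\bb Z(\pt)=H\bb Z$$
the second map is onto on $\pi_0$. Hence $\pi_i\Sk\cong\pi_iI(\pt)$ for $i\ne0$. These groups are uniquely $p$-divisible by Theorem~\ref{main}, and so
Theorem~\ref{known}(3) identifies them with $\pi_i(\cc S)[1/p]$.

(2). By (1) the ring $\Sk$ is connective, and its Postnikov truncation is an $E_\infty$-map $\Sk\to H\bb Z$ with $p$-invertible fibre. Therefore the square of $E_\infty$-rings
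\begin{equation}\label{square}
\vcenter{\xymatrix{\Sk\ar[r]\ar[d]&H\bb Z\ar[d]\\ \Sk[1/p]\ar[r]&H\bb Z[1/p]}}
\end{equation}
is cartesian. Its lower left corner is $\cc S[1/p]$ by Theorem~\ref{known}(3).

(3). An object of the target is a triple $(M',M'',\theta)$, where $M'\in Sp[1/p]$, $M''\in D(\bb Z)$ and $\theta:H\bb Z\wedge M'\simeq M''[1/p]$. Extension of scalars along~\eqref{square}
is symmetric monoidal and has the right adjoint
   $$R(M',M'',\theta)=M'\times_{M''[1/p]}M''.$$
Smashing~\eqref{square} over $\Sk$ with a module shows that the unit of the adjunction is an equivalence. It remains to show that $R$ detects zero objects.
Suppose $R(M',M'',\theta)=0$. Both $M'$ and $M''[1/p]$ are $p$-invertible, hence so is $M''$. Then $M''\simeq M''[1/p]$, and so $M'\simeq R(M',M'',\theta)=0$.
Now $\theta$ shows that $M''=0$. The description of $SH\to SH_k$ follows from transitivity of extension of scalars.
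\end{proof}

Theorem~\ref{glue} extends from the point to varieties of small dimension. Here we use the following theorem of Bachmann and
Hopkins~\cite[\S1.6]{BH}: the spectrum $M\bb Z\wedge M\bb Z/p$ is a free $M\bb Z/p$-module on the monomials in classes $\tau_i,\xi_i$, $i\geq1$, of weight $p^i-1$, in which each $\tau_i$ occurs at most once.

\begin{cor}\label{range}
Theorem~\ref{glue}'s square remains cartesian if $\pt$ is replaced by any $X\in\Sm/k$ with $\dim X\leq p-2$.
\end{cor}

\begin{proof}
By the quoted theorem the cofibre of the unit $M\bb Z/p\to M\bb Z\wedge M\bb Z/p$ is $(p-1)$-effective. Hence so is its desuspension $M\bb Z\wedge I/p$. If $I/p$ is $j$-effective
with $j<p-1$, the cofibre sequence
   $$I\wedge I/p\to I/p\to M\bb Z\wedge I/p$$
shows that it is $(j+1)$-effective. By induction $I/p$ is $(p-1)$-effective, and so is $I/p\wedge E$. By Theorem~\ref{main} the spectrum $(I\wedge E)(X)/p$ is $p$-invertible, and therefore zero.
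Now argue as for Theorem~\ref{glue}.
\end{proof}

We close the section with birational invariance. Let $H_*^S(Y,A)$ denote Suslin homology, that is, the homology of the complex $\bb Z_{tr}(Y)(\Delta^\bullet_k)\otimes A$.

\begin{thm}\label{bir}
Let $U$ be a dense open subscheme of $Y\in\Sm/k$, and let $\nu\geq1$.
\begin{enumerate}
\item If $X\in\Sm/k$ and $\dim X<\mathrm{codim}_Y(Y-U)$, then $(\Sigma^\infty_TU_+)(X)\to(\Sigma^\infty_TY_+)(X)$ is an equivalence modulo $p^\nu$. In particular,
$M_{fr}(U)(\pt)/p^\nu\simeq M_{fr}(Y)(\pt)/p^\nu$ for infinite $k$.
\item The map $H^S_*(U,\bb Z/p^\nu)\to H^S_*(Y,\bb Z/p^\nu)$ is an isomorphism.
\end{enumerate}
\end{thm}

\begin{proof}
If $Y-U$ has codimension at least $n$, then $Y/U\in SH_{S^1}(k)$ is $n$-effective. This follows from homotopy purity by stratifying $Y-U$ into smooth pieces~\cite[Lemma~3.1(5)]{BE}.
So (1) is a case of Theorem~\ref{main}.

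For (2), let $\Gamma$ be the endofunctor of $SH_{S^1}(k)$ obtained by passing to $DM^{\mathrm{eff}}(k)$ and then forgetting transfers. It preserves colimits.
By~\cite[\S3.2]{Voe00}, $\Gamma(Y_+)=\Lm\bb Z_{tr}(Y)$, and the value of this object at $\pt$ is the Suslin complex of $Y$. Since $Y/U$ is $1$-effective, it suffices to show that
$G(\pt)$ is $p$-invertible for $G=\Gamma(Y'_+\wedge T)$ and any $Y'\in\Sm/k$.

We repeat the argument of Proposition~\ref{split} with $Z=Y'\times\bb P^1$. We have $G=\Lm P$, where $P$ is the presheaf of abelian groups $\bb Z_{tr}(Z)/\bb Z_{tr}(Z^\circ)$.
Let $C$ be a finite correspondence from $V\in\Sm/k$ to $Z$. The image of its support in $V\times\bb P^1$ is finite over $V$, so it meets $V\times\bb A^1$ in some $W\in\cc Q(V)$. The class of
$\mu\circ(C\times\id_{\bb A^1})$ in $P(V\times\bb A^1)$ vanishes outside $W$. Thus $C\mapsto\mu\circ(C\times\id_{\bb A^1})$ is a map of presheaves
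   $$\bb Z_{tr}(Z)(V)\to\ker\bigl(P(V\times\bb A^1)\to\colim_{W\in\cc Q(V)}P(V\times\bb A^1-W)\bigr).$$
The kernel maps naturally to the homotopy fibre $Q^1P(V)$, and hence to $\wt Q^1G(V)$. Composing with $\epsilon$ gives the canonical map $\bb Z_{tr}(Z)\to G$. After applying $\Lm$ the latter becomes the split epimorphism $\Gamma(q)$.
So $G(\pt)$ is a retract of $(\Lm\wt Q^1G)(\pt)$, which is $p$-invertible by Proposition~\ref{Qvanish}.
\end{proof}

\section{Convergence of the slice tower}\label{slices}

For $E\in SH(S)$ let $f_nE\to E$ be the universal map from an $n$-effective spectrum, and let $s_nE$ be the cofibre of $f_{n+1}E\to f_nE$~\cite{Voe02}. The functors $f_n$ and $s_n$ preserve colimits.
For $X\in\Sm/S$ and $b\in\bb Z$ write
   $$E(X;b):=\map(\bb G^{\wedge b}\wedge\Sigma^\infty_TX_+,E).$$
These functors preserve limits and jointly detect zero objects of $SH(S)$.

\begin{thm}\label{finite}
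Suppose $r_p(S)<\infty$. Let $E\in SH(S)$ be arbitrary, $X\in\Sm/S$ and $b\in\bb Z$. Then $(f_nE)(X;b)$ is $p$-invertible for $n>b+r_p(X)$. Consequently $\lim_nf_n(E/p)=0$, and
$(E/p)(X;b)$ has a finite filtration with layers
   $$(s_nE/p)(X;b),\qquad b\leq n\leq b+r_p(X).$$
\end{thm}

\begin{proof}
The first claim is Theorem~\ref{main} for the $(n-b)$-effective spectrum $\bb G^{\wedge(-b)}\wedge f_nE$. It shows that each tower $n\mapsto(f_nE/p)(X;b)$ is eventually zero, so the limit vanishes.
The filtration is given by this tower, since $(f_bE)(X;b)\simeq E(X;b)$ by the universal property of $f_b$.
\end{proof}

\begin{cor}
Suppose $r_p(S)<\infty$ and $E\in SH(S)$.
\begin{enumerate}
\item If $s_n(E/p)=0$ for all $n$, then $E/p=0$.
\item If $E$ is effective, then $E/p$ is complete with respect to the Hopf map $\eta:\bb G\to\one$.
\item If $S=\spec k$, $E$ is effective and $M\bb Z\wedge E/p=0$, then $E/p=0$.
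\end{enumerate}
\end{cor}

\begin{proof}
(1) follows from the finite filtration of Theorem~\ref{finite}. In (2) the fibre of the completion map is $\lim_j\bb G^{\wedge j}\wedge E/p$. The spectrum $\bb G^{\wedge j}\wedge E$ is $j$-effective,
so this tower is eventually zero at each $(X;b)$. In (3) we have $E/p\simeq I^{\wedge j}\wedge E/p$ for all $j$. Thus $E/p$ is $j$-effective for all $j$, its slices vanish, and (1) applies.
\end{proof}

Return to a perfect field $k$ of characteristic $p$. Following~\cite{Lev13}, let $SH_{\mathrm{fin}}(k)$ be the thick subcategory of $SH(k)$ generated by the spectra $T^j\wedge\Sigma^\infty_TY_+$ with $Y$ smooth
projective and $j\in\bb Z$. Let $\Pi_{a,b}E$ be the Nisnevich sheaf associated with $X\mapsto\pi_aE(X;b)$. For $n\geq m$ let $\Fil^n\Pi_{a,b}f_mE$ be the image of $\Pi_{a,b}f_nE$ in $\Pi_{a,b}f_mE$.
Note that $\Pi_{a,b}f_mE=\Pi_{a,b}E$ for $m\leq b$. Voevodsky's conjecture, as formulated in~\cite[Conjecture~1]{Lev13}, says that these filtrations are separated for $E\in SH_{\mathrm{fin}}(k)$.

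\begin{thm}[{Levine~\cite[Theorem~4 and Section~7]{Lev13}}]\label{levine}
Suppose $k$ has finite cohomological dimension. Let $E\in SH_{\mathrm{fin}}(k)$, $x\in X\in\Sm/k$ and $a,b,m\in\bb Z$. Then $(\Fil^n\Pi_{a,b}f_mE)_x[1/p]=0$ for all large $n$.
\end{thm}

The last theorem settles the question about $p$-torsion raised in the introduction of~\cite{Lev13}.

\begin{thm}\label{converge}
Let $k$ be a perfect field of characteristic $p$ and $E\in SH_{\mathrm{fin}}(k)$.
\begin{enumerate}
\item There is an integer $n_0$, depending only on $E$, such that for all $X\in\Sm/k$, $b\in\bb Z$ and $n>\max(n_0,b+\dim X)$ every element of $\pi_*(f_nE)(X;b)$ has finite order prime to $p$.
\item If $k$ has finite cohomological dimension, then for all $x\in X\in\Sm/k$ and $a,b,m\in\bb Z$ one has $(\Fil^n\Pi_{a,b}f_mE)_x=0$ for all large $n$.
\end{enumerate}
In particular, over finite fields and algebraically closed fields of characteristic $p$ these filtrations are finite at every stalk, with integral coefficients.
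\end{thm}

\begin{proof}
(1). We first show that $f_nE\otimes\bb Q=0$ for $n$ larger than some $n_0$. The spectra with this property form a thick subcategory, so we may assume that $E=T^j\wedge\Sigma^\infty_TY_+$ with $Y$ smooth projective
of pure dimension $r$. Since $-1$ is a sum of squares in $k$, the unit $\one\otimes\bb Q\to M\bb Z\otimes\bb Q$ is an equivalence~\cite[Theorem~16.1.4 and Corollary~16.2.14]{CD}. By duality, the homotopy groups of
$(E\otimes\bb Q)(X;n)$ are rational motivic cohomology groups of $X\times Y$ of weight $j+r-n$. They vanish for all $X$ if $n>j+r$. For such $n$ we get $f_nE\otimes\bb Q=f_n(E\otimes\bb Q)=0$.

For $n>\max(n_0,b+\dim X)$ the groups $\pi_*(f_nE)(X;b)$ are therefore torsion. They are uniquely $p$-divisible by Theorem~\ref{finite}, so they have no $p$-torsion.

(2). Apply (1) to the \'etale $X$-schemes. For large $n$ it shows that all elements of $(\Pi_{a,b}f_nE)_x$, and hence of its quotient $(\Fil^n\Pi_{a,b}f_mE)_x$, have finite order prime to $p$.
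By Theorem~\ref{levine} the latter group is $p$-primary torsion for large $n$. So it is zero.
\end{proof}

\end{document}
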